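\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{defi}{Definition}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Decomposition of $2\ell$-regular graphs into paths of length $\ell$, for all large $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $P_\ell$-decomposition of a graph is a partition of its edges into paths of length $\ell$. Graham and H\"aggkvist (1989) conjectured that every $2\ell$-regular graph decomposes into copies of any given tree with $\ell$ edges. For paths, this is the even counterpart of a conjecture of Favaron, Genest, and Kouider (2010). It was known for small $\ell$ and for graphs of large girth. We prove it for all sufficiently large $\ell$, with no further assumption on the graph. We also prove that every $\ell$-regular bipartite graph has a $P_\ell$-decomposition when $\ell$ is large and even. Both results follow from an asymptotically sharp theorem: every connected regular graph of even degree $d$ has an Euler tour in which any $(1-o(1))d$ consecutive edges form a path.

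\smallskip\noindent\textbf{keywords:} Decomposition, Path, Regular graph, Euler tour.
\end{abstract}

\section{Introduction}

Graphs are finite, and they are simple unless we call them multigraphs. A \emph{decomposition} of a graph is a partition of its edge set into subgraphs. It is an \emph{$H$-decomposition} if all of them are copies of $H$. We write $P_\ell$ for the path with $\ell$ edges.

Kotzig~\cite{Ko} showed in 1957 that a cubic graph has a $P_3$-decomposition exactly when it has a perfect matching. In 2010, Favaron, Genest, and Kouider~\cite{FGK} conjectured that a perfect matching $M$ forces a $P_{2k+1}$-decomposition in every $(2k+1)$-regular graph $G$. This was confirmed for triangle-free $5$-regular graphs~\cite{BMW}, for girth at least $2k$~\cite{BMOW}, and by Botler and Hoffmann~\cite{BH} for graphs with certain spanning Cayley graphs. The natural approach is to use the edges of $M$ as the middle edges of the paths. This requires, to begin with, a $P_k$-decomposition of the $2k$-regular graph $G-M$, whose existence is the path case of an older conjecture (see~\cite{Ha}).

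\begin{conjecture}[Graham--H\"aggkvist, 1989]\label{conj}
If $T$ is a tree with $\ell$ edges, then every $2\ell$-regular graph and every $\ell$-regular bipartite graph admits a $T$-decomposition.
\end{conjecture}

For the host graph $K_{2\ell+1}$ this is Ringel's conjecture, now a theorem for large $\ell$~\cite{MPS,KS}. For arbitrary host graphs, the conjecture has remained open even for paths. In 1999, Kouider and Lonc~\cite{KL} proved the path case for $2\ell$-regular graphs of girth at least $(\ell+3)/2$, and its bipartite version for even $\ell$ under the same girth condition. In 2017, Botler and Talon~\cite{BT} settled $8$-regular graphs, and Botler, Mota, Oshiro, and Wakabayashi~\cite{BMOW} settled $2m\ell$-regular graphs with $m$ large in terms of $\ell$. In 2024, Montgomery, M\"uyesser, Pokrovskiy, and Sudakov~\cite{MMPS} proved an approximate result: for large $d$, all but $\eps nd$ edges of a $d$-regular graph of order $n$ decompose into paths of length $\lceil(1-\eps)d\rceil$. We obtain an exact result.

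\begin{theorem}\label{thm:GH}
There is $\ell_0$ such that, for all $\ell\ge\ell_0$, every $2\ell$-regular graph admits a $P_\ell$-decomposition. If $\ell\ge\ell_0$ is even, then so does every $\ell$-regular bipartite graph.
\end{theorem}

We find the paths by cutting an Euler tour. A \emph{segment} of a tour is a sequence of consecutive edges, where the tour is repeated periodically. The tour is \emph{$\ell$-self-avoiding} if every segment of length at most $\ell$ is a path. H\"aggkvist and Kriesell conjectured that such a tour exists in every Eulerian graph whose minimum degree is large in terms of $\ell$. Bensmail, Harutyunyan, Le, and Thomass\'e~\cite{BHLT} proved this for $4$-edge-connected graphs, and Le~\cite{Le} proved it in general. To reach Theorem~\ref{thm:GH}, the degree must be as small as $2\ell$. We determine the asymptotically correct degree for nearly regular graphs.

\begin{theorem}\label{thm:main}
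For every $\eps>0$ there are $\delta>0$ and $d_0$ such that the following holds for $d\ge d_0$. Let $G$ be a connected graph whose degrees are even and lie between $(1-\delta)d$ and $d$. Then $G$ has a $(1-\eps)d$-self-avoiding Euler tour. If $G$ is bipartite, then it has a $(2-\eps)d$-self-avoiding Euler tour.
\end{theorem}

The graphs $K_{d+1}$ and $K_{d,d}$ show that the constants $1$ and $2$ are best possible. For the graphs in the conjecture of Favaron, Genest, and Kouider, the error term $\eps nd$ of~\cite{MMPS} becomes linear in $n$.

\begin{corollary}\label{cor:odd}
Let $\eps>0$, and let $d$ be odd and large. If a $d$-regular graph of order $n$ has a perfect matching, then all but at most $3n/2$ of its edges decompose into paths of length $\lfloor(1-\eps)d\rfloor$.
\end{corollary}

Section~\ref{sec:tools} collects tools. In Section~\ref{sec:packing} we pack paths of nearly optimal length so that few edges remain \emph{at every vertex}. In Section~\ref{sec:connected} we join such paths into an Euler tour of a highly edge-connected graph, and in Section~\ref{sec:cuts} we deal with small cuts.

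Several ideas come from earlier work. We pack in rounds, as in R\"odl's nibble~\cite{Ro}. Joining the components of path forests through reserved vertices is central in~\cite{MMPS}. Pushing the uncovered edges into a small vertex set is the cover-down step of iterative absorption (see~\cite{GKO}). Preserving connectivity by a bounded-degree system of short paths is from~\cite{BHLT}. The use of dummy edges and auxiliary cliques for small cuts is from~\cite{Le}. Our main new ingredients are the evenly distributed self-avoiding walks of Lemma~\ref{lem:walk} and the color orders of Section~\ref{sec:connected}.

\bigskip\noindent\textbf{Notation.}
We put $\lambda=2$ when proving the bipartite statement, and $\lambda=1$ otherwise. The number $d$ is large compared with all constants, and $o(1)$ refers to $d\to\infty$. Implicit constants may depend on the fixed parameters, except that those in $O(\gamma)$ and $O(\delta)$ are absolute. Throughout,
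\[
\omega=d^{1/1000},\qquad \xi=\omega^{-1},\qquad \rho=\omega^{-10}.
\]
We write $d_H(x)$ for the degree of $x$ in $H$, and $d_H(x,Y)$ for its number of neighbors in $Y$. Every edge has two \emph{half-edges}. A \emph{transition} of a tour is a pair of half-edges that it uses consecutively at a vertex.

\section{Random choices and Euler tours}\label{sec:tools}

We use the following known results.

\begin{enumerate}[(T1)]
\item (Lov\'asz~\cite{Lo68}) A graph with all degrees odd decomposes into paths so that each vertex is an end of exactly one. Adding pendant edges, we see that every graph decomposes into paths so that each vertex is an end of at most two.
\item (Mendelsohn--Dulmage~\cite{MD}) Let $X$ and $Y$ lie in opposite sides of a bipartite graph. If some matching covers $X$ and some matching covers $Y$, then some matching covers $X\cup Y$.
\item (Beck--Fiala~\cite{BF}) If each element of a finite set system lies in at most $s$ sets, then real weights on the elements can be rounded up or down so that the weight of every set changes by at most $s$.
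\item If $4\mid\kappa$, then a $\kappa$-edge-connected multigraph of maximum degree $\Delta$ has two edge-disjoint spanning trees of maximum degree at most $4\Delta/\kappa+2$. Indeed, it has $\kappa/2$ edge-disjoint spanning trees~\cite{NW,Tu}, and we average each half of them. By Singh and Lau~\cite{SL}, a fractional spanning tree of maximum degree at most an integer $b$ contains in its support a spanning tree of maximum degree at most $b+1$.
\item (Jackson~\cite[Theorem~6.3]{Ja}) In a connected loopless multigraph with even degrees, forbid some transitions, so that each half-edge at $v$ is in at most $\max\{0,d(v)/2-2\}$ of them. Then some Euler tour has no forbidden transition.
\item (Lov\'asz~\cite{Lo76}) In a multigraph with even degrees, the non-loop edges at any vertex can be paired so that splitting off all pairs preserves the edge-connectivity between every two other vertices.
\end{enumerate}

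Since our graphs may have arbitrarily many vertices, all random choices go through the Local Lemma.

\begin{lemma}\label{lem:random}
Consider finitely many independent random variables and a family of sums, each consisting of independent terms in $[0,C]$, where $C\ge1$ is constant. Suppose that each sum is determined by at most $d^{10}$ variables, and each variable is used by at most $d^{10}$ sums. Then, in some outcome, every sum $X$ satisfies
\[|X-\E X|\le\sqrt{\E X}\log d+\log^2d.\]
\end{lemma}

\begin{proof}
By Bernstein's inequality, each bound fails with probability at most $2\exp(-\log^2d/(2C))$. Each failure is mutually independent of all but at most $d^{20}$ others, so the Local Lemma applies.
\end{proof}

The next lemma is in the spirit of the subtour patching of Gilmore and Gomory~\cite{GG}.

\begin{lemma}\label{lem:list}
Let the half-edges at each vertex of a connected multigraph be listed as $e_1,\dots,e_s,f_1,\dots,f_s$. Then there is an Euler tour in which every transition has the form $\{e_i,f_j\}$ with $|i-j|\le2$.
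\end{lemma}

\begin{proof}
Start with the transitions $\{e_i,f_i\}$, which give a decomposition into closed trails. Consider in turn each vertex and each odd $i<s$. If $e_i$ and $e_{i+1}$ lie in different closed trails, exchange their partners. This merges the two trails. Then do the same for each even $i<s$. Each $f_j$ moves by at most two places. In the end, all half-edges at any vertex lie in one closed trail, so there is only one.
\end{proof}

\section{Packing long paths}\label{sec:packing}

\subsection{Evenly distributed self-avoiding walks}

In the next lemma, think of each pair $\{x,\bar x\}$ as the two ends of a short path. A walk enters at $x_j$, leaves at $\bar x_j$, and goes through $w_j$ to a new pair. The lemma says that such walks can be self-avoiding and still use all pairs equally.

\begin{lemma}\label{lem:walk}
Let $0<\beta<1/2$ and $\theta\in\{1,2\}$. Let $K$ be large in terms of $\beta$, and let $J\le(1-\beta)K$. Let $Z$ be a finite set partitioned into pairs $\{x,\bar x\}$. Let $Z_1,\dots,Z_J\subseteq Z$ each contain $\theta$ elements of every pair, with $Z_{j+1}=\{\bar x\colon x\in Z_j\}$.

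For $j<J$ and $x\in Z_{j+1}$, let $\pi_j(x,\cdot)$ be a probability distribution on a finite set $W_j$, and put $m_j(w)=\sum_x\pi_j(x,w)$. Suppose that, whenever $m_j(w)>0$, the distribution $\pi_j(\cdot,w)/m_j(w)$ has at most $K^3$ atoms, each of mass at most $1/(\theta K)$.

Then there is a measure $\mu$ on the sequences $x_1w_1x_2\cdots w_{J-1}x_J$ in which the $x_j\in Z_j$ belong to distinct pairs, such that $\mu(x_j=x)=1$ for all $x\in Z_j$, and
\[\mu(\bar x_j=x,\ w_j=w)=\mu(x_{j+1}=x,\ w_j=w)=\pi_j(x,w).\]
\end{lemma}

\begin{proof}
Put $a_j=1-(1+\beta/2)(j-1)/K$ and $c_j=(1+\beta/2)/a_j$. Then $a_j\ge\beta/2$ and $a_{j+1}=a_j(1-c_j/K)$. Call $x_1w_1\cdots x_j$ a \emph{history}, and call an element \emph{used} if its pair meets $\{x_1,\dots,x_j\}$. We construct measures $\mu_j$ on histories, starting with weight $1$ on each element of $Z_1$.

Given $\mu_j$, choose $w_j$ according to $\pi_j(\bar x_j,\cdot)$. Fix $w$ with $m_j(w)>0$. The histories that continue with $w$ have total weight $m_j(w)$. Let $\nu$ be their normalized distribution, and put $u=\pi_j(\cdot,w)/m_j(w)$. We shall couple $\nu$ and $u$ so that $x_{j+1}$ is unused and, given the history and $w$, equals $x$ with probability at most $c_ju(x)$. Such couplings give the required marginals. They also ensure that
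\begin{equation}\label{eq:hazard}
\text{after any history of $i$ steps, a given pair comes next with probability}\le c_i/K.
\end{equation}
By induction, we may assume \eqref{eq:hazard} for $i<j$.

For every set $\mathcal H$ of histories,
\begin{equation}\label{eq:smooth}
\nu(\mathcal H)=\sum_xu(x)\,\mu_j(\mathcal H,\ \bar x_j=x)\le\frac{\mu_j(\mathcal H)}{\theta K}.
\end{equation}
The histories that use a given pair have $\mu_j$-weight $\theta j$. Hence each element is used with $\nu$-probability at most $j/K$. Also, the elements used by any one history have $u$-mass at most $j/K$.

Put $\zeta=\beta^2/100$. Fix a subset $S$ of the support of $u$, and put $\sigma=u(S)$. Let $X_i$ be the $u$-mass of the elements of $S$ that are unused after $i$ steps. We claim that
\begin{equation}\label{eq:spread}
\nu\big(X_j<a_j(\sigma-\zeta^2)\big)\le\zeta^2 .
\end{equation}
The histories that use some element of $S$ have $\mu_j$-weight at most $2K^4$. Condition on such a history up to the first step at which this happens. At that step $X_i/a_i\ge\sigma-1/K$. From then on, by \eqref{eq:hazard}, $X_i/a_i$ is a submartingale with increments $O(1/K)$. By Azuma's inequality, the event in \eqref{eq:spread} has conditional probability $e^{-\Omega(K)}$. Now \eqref{eq:smooth} gives \eqref{eq:spread}.

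For a set $\mathcal H$ of histories with $\nu(\mathcal H)=m$, let $F$ be the $(\nu\times u)$-mass of the pairs $(h,x)\in\mathcal H\times S$ with $x$ unused in $h$. By the max-flow min-cut theorem, the coupling exists provided that $c_jF\ge m+\sigma-1$ for all $\mathcal H$ and $S$. Assume that $m+\sigma>1$. If $\sigma\le\zeta$, then
\[c_jF\ge c_j\sigma(m-j/K)\ge c_j\sigma(a_j-2\zeta)\ge\sigma .\]
If $m\le\zeta$, then in the same way $c_jF\ge c_jm(\sigma-j/K)\ge m$. Otherwise, \eqref{eq:spread} gives
\[c_jF\ge c_ja_j(m-\zeta^2)(\sigma-\zeta^2)\ge(1+\beta/2)(1-\zeta)^2m\sigma\ge m\sigma .\]
In each case $c_jF\ge m+\sigma-1$.
\end{proof}

\subsection{Frames}

For the rest of this section, fix $0<\alpha<1$, and let $\gamma>0$ be small in terms of $\alpha$. Let $D=\Theta(d)$. Let $k=(1+o(1))\omega^{100}$ be an even integer, and put
\[J=\lceil(\lambda-\alpha)D/k\rceil,\qquad s=\xi/J .\]
Let $H$ and $R$ be edge-disjoint graphs on the same vertex set. We assume that $H\cup R$ has maximum degree at most $d+1$, and that it is bipartite if $\lambda=2$. We call $R$ \emph{$\gamma$-typical} if its degrees are $(1\pm\gamma)\rho D$ and any two vertices have at most $(1+\gamma)\rho^2D$ common neighbors. We also fix a family of vertex sets, called \emph{test sets}. Their sizes lie between $d/\omega^6$ and $d+1$, and each vertex is in at most $d+1$ of them.

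\begin{defi}
A \emph{frame} consists of vertex-disjoint $k$-vertex paths of $H$, called \emph{bars}, and disjoint vertex sets $Y_1,W_1,\dots,Y_J,W_J$ that avoid the bars.
\end{defi}

\begin{lemma}\label{lem:frames}
Let $R$ be $2\gamma$-typical, and let the degrees of $H$ lie between $(1-2\gamma)h$ and $h$, where $\rho d\le h\le d+1$. Put $p(v)=d_H(v)/h$. There are $N=(1+o(1))\xi h$ frames, with all their bars edge-disjoint, for which the following hold.
\begin{enumerate}[\rm(F1)]
\item In each frame, every vertex has $(1\pm O(\gamma))\rho Ds$ neighbors in $R$ in each $Y_j$ and each $W_j$. Any two vertices have at most $(1+O(\gamma))\rho^2Ds$ common $R$-neighbors in $Y_j$.
\item In each frame, every vertex has $(1\pm O(\gamma))2\rho D/k$ bar ends as $R$-neighbors. Every test set $S$ contains $(1\pm O(\xi))(2/k)\sum_{x\in S}p(x)$ bar ends.
\item Every vertex $v$ is incident to $(1\pm O(\xi))2Np(v)$ bar edges in total, and is a bar end in at most $3N/k$ frames.
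\item For every edge of $R$, there are at most $k^2\omega^2$ frames in which both its ends lie in $Y_j\cup W_j$ for a common $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $\lceil k^2\omega\rceil$ batches of $N'=\lceil h/(k^2\omega^2)\rceil$ frames. Let $H'$ be the part of $H$ that is unused at the start of a batch, and put $p'(v)=d_{H'}(v)/h=(1-O(\xi))p(v)$. Give each edge $uv$ of $H'$ the weight $1/(p'(u)p'(v))\le2$. For $1\le i\le k$, put
\[a_i=\frac{(1-4\xi)(1-i\xi/k)}{k},\qquad b_i=\frac{(1-4\xi)(1+i\xi/k)}{k}.\]
Independently for each frame of the batch and each vertex $v$, place $v$ in at most one of the sets $Y_j,W_j,B_i$. It goes to each $Y_j$ and each $W_j$ with probability $s$, and to $B_i$ with probability $p'(v)b_i$. Also define $A_i\subseteq B_i$ at random, so that $v\in A_i$ with probability $p'(v)a_i$.

The expected weight of the edges from any vertex to $A_i$ is exactly $ha_i$, and to $B_i$ it is exactly $hb_i$. By Lemma~\ref{lem:random}, we may assume that these weights have error $o(h\xi/k^2)$. In the same application, we require concentration of the following quantities:
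\begin{itemize}
\item the degrees and codegrees in (F1);
\item the intersections of $R$-neighborhoods and test sets with $A_1$, $A_k$, and $B_k$;
\item for each vertex and each $i$, the numbers of frames in which it lies in $A_i$ and in $B_i$;
\item the counts in (F4), restricted to this batch.
\end{itemize}

Build the frames of the batch one at a time. Earlier frames of the batch remove weight at most $4N'=o(h\xi/k^2)$ at each vertex. Consecutive values of $ha_i$, and of $hb_i$, differ by at least $h\xi/(2k^2)$. So, in the unused graph, every weighted degree into $B_{i+1}$ exceeds every weighted degree into $B_i$. By Hall's theorem, $B_i$ can be matched into $B_{i+1}$. Similarly, $A_{i+1}$ can be matched into $A_i$.

Start with $S_1=A_1$. Given $A_i\subseteq S_i\subseteq B_i$, use (T2) to match $S_i$ onto a set $S_{i+1}$ with $A_{i+1}\subseteq S_{i+1}\subseteq B_{i+1}$. The union of these matchings is the set of bars. The bars cover each $A_i$ and lie in $\bigcup B_i$, and their ends form $A_1\cup S_k$. Hence (F1)--(F3) follow from the concentration above. Each count in (F4) has mean $O(N'Js^2)<1$ in a batch, so it is $O(\log^2d)$. Summing over the batches gives (F4).
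\end{proof}

\subsection{The packing lemma}

\begin{lemma}\label{lem:pack}
Let $R$ be $\gamma$-typical, and let the degrees of $H$ lie between $(1-\gamma)h_0$ and $h_0$, where $h_0=\Theta(d)$. Then $H\cup R$ contains edge-disjoint paths, each of length at least $(\lambda-\alpha)D$, such that
\begin{enumerate}[\rm(i)]
\item every vertex is incident to at most $\rho d$ uncovered edges of $H$;
\item every vertex is an end of at most $d/\omega^{70}$ paths;
\item every test set $S$ contains $(1\pm o(1))\sum_{x\in S}d_H(x)/(Jk)$ path ends, counted with multiplicity.
\end{enumerate}
\end{lemma}

\begin{proof}
We remove paths in rounds, as long as the maximum degree $h$ of the remaining part of $H$ exceeds $\rho d$. In describing a round, we write $H$ and $R$ for the remaining graphs. We assume that they satisfy the hypotheses of Lemma~\ref{lem:frames}, and verify this at the end. Take the frames given by that lemma.

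\smallskip\noindent\textbf{A fractional packing.}
Fix a frame, and let $Z$ be its set of bar ends, paired by the bars. If $\lambda=1$, put $Z_j=Z$. If $\lambda=2$, each bar has one end in each side of the bipartition, since $k$ is even. In this case let the sets $Z_j$ alternate between the two sides. Put $\theta=2/\lambda$.

To define $\pi_j(x,\cdot)$, move from $x$ to a uniformly random $R$-neighbor $y\in Y_j$, and then to a uniformly random $R$-neighbor $w\in W_j$ of $y$. By (F1) and (F2), whenever $m_j(w)>0$,
\[\pi_j(x,w)\le\frac{1+O(\gamma)}{Ds},\qquad m_j(w)=(1\pm O(\gamma))\frac{2}{ks}.\]
Thus Lemma~\ref{lem:walk} applies with $K=(1-O(\gamma))\lambda D/k$ and $\beta=\alpha/3$.

Turn each sequence into a path as follows. Traverse the $j$th bar from $x_j$ to $\bar x_j$, and continue along $\bar x_j\,y\,w_j\,y'\,x_{j+1}$. Here $y$ and $y'$ are drawn from the distribution of the middle vertex of the two-step walk, conditioned on $(\bar x_j,w_j)$ and on $(x_{j+1},w_j)$, respectively. If $y=y'$, use $\bar x_j\,y\,x_{j+1}$ instead. The sets $Y_j,W_j$ are disjoint, so we obtain a path. It contains $J$ bars and has length at least $Jk$. Its \emph{joints} are its vertices that are not inner vertices of bars.

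If $\lambda=2$, add the two measures obtained from the two choices of $Z_1$. In both cases, divide by $2J$. By Lemma~\ref{lem:walk}, each bar now has weight $1$, and each bar end is an end of paths of total weight $1/J$. The marginals in that lemma, with (F1) and (F2), also give the following bounds within one frame:
\begin{itemize}
\item an edge from a bar end to $Y_j$ has weight $O(1/(\rho\xi D))$;
\item an edge between $Y_j$ and $W_j$ has weight $O(1/(k^2\rho\xi^2))$;
\item a vertex of $Y_j\cup W_j$ has weight $O(1/(k\xi))$.
\end{itemize}
Now sum over all frames, using (F3) and (F4). Each edge of $R$ has weight $O(\omega^{14})$, and the paths with a given joint have weight $O(d/k)$.

\smallskip\noindent\textbf{Rounding.}
Multiply the weights by $M=d^{10}$. Apply (T3) to the sets of paths that have a given bar, a given edge of $R$, a given joint, or a given bar end of a given frame as an end. Each path is in at most $d$ of these sets. We obtain a multiset of paths in which each of these counts is within $d$ of $M$ times its weight.

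Two members \emph{conflict} if they share a bar or an edge of $R$. Members that do not conflict are edge-disjoint. Each member conflicts with at most $\Delta=O(JM\omega^{14})$ others. Put $\eta=1/(J\omega^{20})$, and select each member independently with probability $\varphi=\eta/M$. Note that $\varphi\Delta=O(\omega^{-6})$.

For each vertex, consider the number of selected $H$-edges at it, and the number of selected paths having it as a joint. For each test set, consider the number of selected path ends in it. We claim that some selection has no conflict and satisfies $|X-\E X|\le\xi\,\E X+\omega^2$ for each of these counts $X$.

Use the asymmetric Local Lemma, with weight $2\varphi^2$ for the event that a given conflicting pair is selected, and weight $d^{-20}$ for each deviation. Each member affects at most $d^2$ counts, and each count involves at most $\E X/\varphi\le d^{14}$ members. A pair event has probability $\varphi^2$ and depends on at most $2\Delta$ pair events and $2d^2$ deviations, so its condition holds. A deviation has probability at most $2\exp(-\Omega(\xi^2\E X+\omega))$. It depends on at most $\Delta\E X/\varphi$ pair events and $d^{16}$ deviations. Its condition therefore only requires probability at most $\frac12d^{-20}\exp(-O(\omega^{-6})\E X)$. Since $\xi^2=\omega^{-2}$, this holds, and the claim follows.

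We have $\eta N=\Omega(\omega^{69})$. By (F2) and (F3), the selected paths have the following properties:
\begin{itemize}
\item they use $(1\pm O(\xi))2\eta Np(v)$ edges of $H$ at each vertex $v$;
\item they have $(1\pm O(\xi))\frac{2\eta N}{Jk}\sum_{x\in S}p(x)$ ends in each test set $S$;
\item each vertex is a joint of at most $2\omega^2$ of them.
\end{itemize}

\smallskip\noindent\textbf{Iteration.}
A round multiplies every degree of $H$ by $1-(1\pm O(\xi))2\eta N/h$, where $2\eta N/h=(2+o(1))\eta\xi$. So there are $O(J\omega^{21}\log d)$ rounds, and during them the ratio of any two degrees changes by a factor $1\pm O(\xi\log d)$. In total, each vertex is a joint $O(J\omega^{23}\log d)\le d/\omega^{70}$ times. Edges of $R$ are used only at joints, so $R$ remains $2\gamma$-typical. Thus the hypotheses of Lemma~\ref{lem:frames} hold in every round, and we obtain (i) and (ii). In each round, the number of ends in $S$ is $(1\pm O(\xi))/(Jk)$ times the decrease of $\sum_{x\in S}d_H(x)$. Summing over the rounds gives (iii).
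\end{proof}

\section{Highly edge-connected graphs}\label{sec:connected}

We prove a version of Theorem~\ref{thm:main} that allows a few additional edges. In Section~\ref{sec:cuts} they will stand for trails through small cuts.

\begin{defi}
A \emph{labeled graph} is a multigraph whose edges are \emph{real} or \emph{dummy}. The real edges form a simple graph, which is bipartite if $\lambda=2$. Each dummy half-edge has a label. An Euler tour is \emph{$\ell$-safe} if
\begin{enumerate}[\rm(S1)]
\item every segment consisting of at most $\ell$ real edges is a path;
\item two dummy half-edges have distinct labels whenever they are joined by a segment of at most $\ell$ real edges (possibly none).
\end{enumerate}
\end{defi}

\begin{theorem}\label{thm:connected}
For every $0<\eps<1$ there are $\delta>0$ and $\kappa\ge4$ such that the following holds for every $\Lambda\ge1$ and all large $d$. Let $G$ be a $\kappa$-edge-connected labeled graph with even degrees. Suppose that every vertex has between $(1-\delta)d$ and $d+1$ real edges and at most $\Lambda$ dummy half-edges, and that every label is used at most $\Lambda$ times. Then $G$ has a $(\lambda-\eps)d$-safe Euler tour.
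\end{theorem}

\begin{proof}
Put $\alpha=\eps/4$, take $\gamma$ as in Section~\ref{sec:packing}, and let $\delta$ be much smaller than $\gamma$. Fix a multiple $\kappa\ge8/\delta$ of $4$, and integers $r\ge100/\alpha$ and $t\ge100r/\alpha$.

By (T4), $G$ has edge-disjoint spanning trees $T_1,T_2$ of maximum degree at most $\delta d$. Choose a set $U$ of \emph{hubs} by taking each vertex with probability $1/\omega$. By Lemma~\ref{lem:random}, we may assume that hubs form a fraction $(1\pm o(1))/\omega$ of the real neighbors of every vertex, both in $G$ and in $G-E(T_1\cup T_2)$.

A \emph{piece} is a trail with both ends in $U$ that has no closed subtrail of real edges, and in which distinct dummy edges share no label. We decompose $G$ into pieces and then put them in order. The first pieces provide connectivity.

\begin{claim}\label{cl:skeleton}
There are edge-disjoint pieces of length at most $8$ that, viewed as edges on $U$, form a connected multigraph of maximum degree $O(1)$. After their removal, every vertex has $(1\pm O(\delta))d$ real edges, of which $(1\pm O(\delta))d/\omega$ lead to hubs.
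\end{claim}

\begin{proof}
Each non-hub chooses at random $10(\Lambda+2)$ real edges to hubs outside $T_1\cup T_2$. Call these edges \emph{spokes}. By Lemma~\ref{lem:random}, we may assume that each hub meets $O(\omega)$ spokes. Let $F$ consist of $T_1$, the spokes, and a subforest of $T_2$ chosen to make all degrees even. All our pieces will lie in $F$, which gives the last assertion.

Orient $T_1$ and $T_2$ towards a root. At each non-hub, mark the half-edges of $F$ that are dummy or are tails of tree edges. There are at most $\Lambda+2$ of them. List them as $e_3,e_8,e_{13},\dots$, and let $f_1,\dots,f_{5(\Lambda+2)}$ be spokes. Complete all lists arbitrarily. Lemma~\ref{lem:list} gives an Euler tour of $F$ in which every marked half-edge forms a transition with a spoke.

Cut this tour at all visits to hubs. In each resulting trail, every edge is among the first two or the last two, so the length is at most $4$. A dummy edge is continued by a spoke at each non-hub end, so each trail has at most one dummy edge. These trails are the edges of a connected multigraph $F'$ on $U$ with even degrees.

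Take a spanning tree of $F'$, and a forest in its complement with the same vertices of odd degree. Their union $F''$ is connected, loopless, and has even degrees. It has an orientation with outdegrees at most $2$. By (T5), it has an Euler tour in which consecutive trails share no label when they meet at a hub of degree above $10\Lambda$. Cut this tour at all visits to hubs of degree at most $10\Lambda$. At every other hub, cut it at each visit that uses an outgoing edge, and at one visit at least.

Every edge of $F''$ is cut at its tail, so each resulting trail consists of at most two edges of $F''$. These trails connect $U$, and each hub is an end of at most $10\Lambda$ of them. Discard the closed ones, and shorten the others to paths in $G$.
\end{proof}

Let $G'$ be the graph of the remaining real edges. Color its vertices uniformly at random with colors from $[t]=\{1,\dots,t\}$. For each $r$-subset $C\subseteq[t]$, let $V_C$ be the set of vertices with color in $C$. Put $q=\omega^{-5}$ and $D=rd/t$. Distribute the edges of $G'$ independently as follows.
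\begin{itemize}
\item An edge $xu$ with $u\in U$ becomes a \emph{link of $x$} with probability $q_x=qd/(\omega\,d_{G'}(x,U))$. No edge is a link of both its ends.
\item The other edges between hubs form a graph $G_U$.
\item Every remaining edge goes to $R_C$ with probability $\rho$, for each $C$ that contains the colors of its ends. Otherwise it goes to $H_C$, for a uniformly random such $C$.
\end{itemize}
Apply Lemma~\ref{lem:random} first to the coloring and then to the distribution of the edges. We may assume the following.
\begin{enumerate}[(a)]
\item Every vertex has $(1\pm o(1))qd/(\omega t)$ links to hubs of each color.
\item Every hub has $(1\pm O(\delta))d/(\omega t)$ neighbors of each color in $G_U$.
\item Each $R_C$ is $\gamma$-typical on $V_C$, and $d_{H_C}(x)=(1\pm o(1))d_{G'}(x)/\binom{t-1}{r-1}$ for $x\in V_C$.
\item For every hub $w$, the set $S_{w,C}=\{x\in V_C\colon xw\text{ is a link of }x\}$ has size $\Theta(qd)$, and
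\[\sum_{x\in S_{w,C}}d_{G'}(x)=(1\pm o(1))\frac rt\sum_{x\in N_{G'}(w)}q_x\,d_{G'}(x).\]
\end{enumerate}

\smallskip\noindent\textbf{The main pieces.}
Apply Lemma~\ref{lem:pack} to each pair $H_C,R_C$, with the sets $S_{w,C}$ as test sets. By (c) and (d), the number of ends in $S_{w,C}$ of the paths obtained for $C$ is $(1\pm o(1))m_w$. Here $m_w=\Theta(qd)$ does not depend on $C$.

For each path obtained for $C$, choose a uniformly random ordering
\[(a,\ c_1,\dots,c_r,\ a',\ b_1,\dots,b_{t-r-2})\]
of $[t]$ with $\{c_1,\dots,c_r\}=C$. Give one end the \emph{target} $a$ and the \emph{order} $(c_1,\dots,c_r,a',b_1,\dots,b_{t-r-2})$. Give the other end the target $a'$ and the order $(c_r,\dots,c_1,a,b_{t-r-2},\dots,b_1)$. By Lemma~\ref{lem:random}, we may assume that every possible order occurs $(1\pm o(1))m_w/(r!(t-r)!)$ times among the ends in $S_{w,C}$ of the paths obtained for $C$.

Now every vertex assigns distinct random links to the path ends at it, each link leading to a hub of the target color. This is possible by (a) and Lemma~\ref{lem:pack}(ii). Extend the paths by these links, keeping the orders of their ends, and call the results \emph{main pieces}. A main piece is a path of length at least $(\lambda-\alpha)D$. It uses at most $r+2$ colors, and each of its ends is its only vertex of that color. By (a) and Lemma~\ref{lem:random}, we may assume that
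\begin{equation}\label{eq:balance}
\parbox{0.8\textwidth}{at every hub $w$, of color $a$, each order of $[t]\setminus\{a\}$ occurs at $(1\pm o(1))K_w$ ends of main pieces, where $K_w=\Theta(\omega)$.}
\end{equation}

\begin{claim}\label{cl:cover}
The edges that are still uncovered decompose into pieces with at most $26$ colors each, so that every hub is an end of $O(1)$ of them.
\end{claim}

\begin{proof}
Let $x$ be a non-hub. An even number of half-edges at $x$ are uncovered. Of these, $\Omega(qd/\omega)$ belong to real edges to hubs, and only $O(\rho d)$ do not. Take each uncovered edge that is dummy or joins two non-hubs, and extend it at each non-hub end by a real edge to a hub. We can do this greedily, using distinct hubs when both ends are extended. Then pair up the remaining edges at each non-hub.

We obtain pieces of length at most $3$, and only real edges between hubs remain uncovered. Each vertex is in $O(qd)$ of these pieces, and each label is in at most $\Lambda$. Partition them greedily into $O(qd)$ \emph{groups}, so that the pieces in a group have the same set of colors and share no vertex and no label.

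We process the groups one at a time, joining their pieces through edges of $G_U$. Each group uses at most two such edges at each hub. Since $qd=o(d/\omega)$, property (b) remains true for the unused edges. Below, a neighborhood means the neighborhood of a hub in the original $G_U$.

Fix a group. Its pieces use at most four colors, so they have at most $m_0=9d/(\omega t)$ ends in each neighborhood. Put $m_i=0.8^im_0$, and select $20$ colors that the group does not use. For the indices $i$ with $m_i\ge\omega$, choose disjoint random sets $Y_i$ of hubs of these colors, where each such hub goes to $Y_i$ with probability $0.27m_i\omega t/(20d)$. These probabilities sum to less than $1$. By Lemma~\ref{lem:random}, we may assume that every hub has at least $0.26m_i$ unused edges to $Y_i$ and at most $0.28m_i$ neighbors in $Y_i$.

Suppose that the group has at most $m_i$ ends in each neighborhood, where $m_i\ge\omega$. Choose one end of each piece at random. By Lemma~\ref{lem:random}, we may assume that each neighborhood has at most $0.51m_i$ chosen ends and at most $0.51m_i$ other ends. Spread each chosen end uniformly over its unused edges to $Y_i$. Each vertex of $Y_i$ receives at most $0.51/0.26<2$. By the integrality of flows, we can extend every chosen end to a vertex of $Y_i$, using each vertex at most twice. Join the pieces that meet.

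The pieces remain vertex-disjoint. Each neighborhood now contains at most $0.51m_i+0.28m_i\le m_{i+1}$ ends. So we may continue until each neighborhood contains fewer than $\omega$ ends of the group.

After all groups have been processed, each neighborhood contains $O(qd\omega)$ ends. By Lemma~\ref{lem:random}, orient the unused edges of $G_U$ so that every hub has at least $d/(3\omega t)$ out-neighbors of each color. For each group, select two further colors. Spread one end of each piece uniformly over its out-neighbors of the first color, and the other end over those of the second. Each hub receives $O(q\omega^2)<1$. Hence all these ends can be extended to distinct hubs. The resulting pieces have at most $4+20+2$ colors.

Finally, partition the uncovered edges, all of which join hubs, according to the pair of colors of their ends. Apply (T1) to each part.
\end{proof}

Call the pieces of Claims~\ref{cl:skeleton} and~\ref{cl:cover} \emph{extra}. Let $A(P)$ be the set of colors of an extra piece $P$, together with color $1$ if $P$ has a dummy edge. Thus $|A(P)|\le30$. For a main piece obtained for $C$, put $A(P)=C\cup\{a,a'\}$.

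Give each end of an extra piece, at a hub of color $a$, an order of $[t]\setminus\{a\}$. We choose these orders to have the following property, which the main pieces already have.
\begin{enumerate}[(O)]
\item The colors of $A(P)\setminus\{a\}$ come first, and the colors outside $A(P)$ appear in opposite orders at the two ends of $P$.
\end{enumerate}

\begin{claim}\label{cl:tour}
There is an Euler tour that traverses the pieces one after another and has the following properties. No two consecutive pieces are extra. Where two pieces meet, the order of one end is the reverse of the order of the other, up to one transposition of adjacent entries.
\end{claim}

\begin{proof}
The pieces decompose $G$. So they form a multigraph on $U$ with even degrees, and it is connected by Claim~\ref{cl:skeleton}. Fix a hub $w$ of color $a$. Choose a sequence $\sigma_1,\dots,\sigma_{Q+1}$ of orders of $[t]\setminus\{a\}$, with $Q=O(1)$, as follows. Every order occurs among $\sigma_1,\dots,\sigma_Q$, consecutive terms differ by an adjacent transposition, and $\sigma_{Q+1}$ is the reverse of $\sigma_1$. Extend it to a cyclic sequence of length $2Q$ by letting $\sigma_{z+Q}$ be the reverse of $\sigma_z$.

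Distribute the ends at $w$ with a given order as evenly as possible among the occurrences of that order. We obtain $2Q$ blocks of ends. By \eqref{eq:balance}, each block has size $\Theta(\omega)$, and the sizes of blocks $z$ and $z+Q$ differ by $o(\omega)$. List the ends block by block. Put the $O(1)$ ends of extra pieces about one third of the way through their block if $z\le Q$, and about two thirds of the way through if $z>Q$. Write the list as $e_1,\dots,e_s,f_1,\dots,f_s$.

If $e_i$ is in block $z$ and $|i-j|\le2$, then $f_j$ is in block $z+Q-1$, $z+Q$, or $z+Q+1$. Moreover, $e_i$ and $f_j$ do not both belong to extra pieces. Apply Lemma~\ref{lem:list}.
\end{proof}

We show that this tour is safe. Write it as a periodic sequence $\dots,P^1,P^2,\dots$ of pieces. Put $A_i=A(P^i)$, and let $a_i$ be the color of the hub at which $P^i$ is followed by $P^{i+1}$. Suppose that $b\in A_i\setminus\{a_i\}$, and let $j>i$ be the next index with $b\in A_j$. We claim that
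\begin{equation}\label{eq:queue}
|A_i|+|A_{i+1}|+\dots+|A_j|>t .
\end{equation}
By (O), the color $b$ has position less than $|A_i|$ in the order at the final end of $P^i$. So it has position at least $t-|A_i|$ at the initial end of $P^{i+1}$. For $i<l<j$, its position decreases by at most $|A_l|$ from the initial end of $P^l$ to that of $P^{l+1}$, by (O) and Claim~\ref{cl:tour}. At the initial end of $P^j$, its position is less than $|A_j|$. This proves \eqref{eq:queue}.

Fix a color $b$. A \emph{run} is a maximal interval of indices $i$ with $b\in A_i$. Since $t>2(r+2)$, inequality \eqref{eq:queue} shows that $i$ and $i+1$ lie in one run only if $b=a_i$. Therefore a main piece in a run of length at least two meets color $b$ only at one of its ends, and it is not an inner member of the run. As extra pieces are not consecutive, a run contains at most one extra piece. Also, all visits to color $b$ during a run take place in a single piece.

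Suppose that $n'$ main pieces lie between two consecutive runs. At most $n'+1$ extra pieces lie there, so \eqref{eq:queue} gives
\[n'(r+2)+30(n'+1)\ge t-2(r+2).\]
Hence $n'\ge(1-\alpha)t/r$. These main pieces have total length at least $(1-\alpha)(\lambda-\alpha)d>(\lambda-\eps)d$.

Thus two visits to a vertex at distance at most $(\lambda-\eps)d$ belong to one run, and so to one piece. This proves (S1). Every piece $P$ with a dummy edge is extra and has $1\in A(P)$. So two dummy edges joined by a segment of at most this length belong to one run for color $1$, and hence to one piece. This proves (S2).
\end{proof}

\section{Graphs with small cuts}\label{sec:cuts}

Fix $0<\eps<1$, and take $\delta$ and $\kappa$ from Theorem~\ref{thm:connected}. Let $d$ be large and even, and put $\ell=(\lambda-\eps)d$. We replace one side of each small cut by a single vertex, using the following invariant.

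\begin{defi}
A connected loopless multigraph with even degrees is \emph{admissible} if its vertices are divided into \emph{real} and \emph{dummy} vertices as follows. Dummy vertices have degree at most $2\kappa$. There is at least one real vertex. Real vertices have degree between $(1-\delta/2)d$ and $d$, and induce a simple graph, which is bipartite if $\lambda=2$.

An Euler tour is \emph{good} if every nonempty closed segment of length at most $\ell$ has a dummy vertex as an inner vertex.
\end{defi}

\begin{lemma}\label{lem:core}
Let $\Gamma$ be admissible, and let $\Gamma_0$ be either $\Gamma$ or $\Gamma-z$ for a dummy vertex $z$. Suppose that $\Gamma_0$ is connected and that any two real vertices are joined by $\kappa$ edge-disjoint paths in $\Gamma_0$. Then $\Gamma$ has a good Euler tour. In the second case, its transitions at $z$ can be prescribed.
\end{lemma}

\begin{proof}
Split off the prescribed pairs at $z$, if there is such a vertex. Then split off the other dummy vertices one at a time by (T6). Any loops at the vertex being split are inserted into one of its pairs. We obtain a $\kappa$-edge-connected multigraph $\Gamma'$ on the real vertices, with unchanged degrees.

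Call the original edges between real vertices real. Every other edge of $\Gamma'$ is dummy, and stands for a trail of $\Gamma$ whose inner vertices are dummy. Label each of its half-edges by the nearest inner vertex of that trail. Each label is used at most $2\kappa$ times. An $\ell$-safe tour of $\Gamma'$ gives a good tour of $\Gamma$. Indeed, a short closed segment with no inner dummy vertex violates (S1) if it starts at a real vertex, and violates (S2) otherwise.

Call a vertex $v$ of $\Gamma'$ \emph{rich} if it has at least $10\kappa$ dummy half-edges. For each rich $v$, add a new graph $B_v$ with real edges, namely $K_{d+1}$ if $\lambda=1$ and $K_{d,d}$ if $\lambda=2$. Move the dummy half-edges at $v$ to distinct vertices of $B_v$, all in one side if $\lambda=2$. Join each of these vertices to $v$ by a real edge, called a \emph{port}.

The resulting labeled graph has even degrees. A cut that splits some set $\{v\}\cup V(B_v)$ has at least $10\kappa$ edges, and every other cut is a cut of $\Gamma'$. So Theorem~\ref{thm:connected}, with $\Lambda=10\kappa$, gives an $\ell$-safe tour. If no vertex is rich, we are done.

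Otherwise, delete the ports and the edges of the graphs $B_v$ from this tour, and identify each $B_v$ with $v$. This cuts the tour into trails of $\Gamma'$ with ends at rich vertices. We keep a trail without edges for each passage through $v$ between two ports. The trail ends at $v$ correspond to its ports and its dummy half-edges, which are equal in number. At each rich vertex, choose a bijection between the ports and the dummy half-edges. This joins the trails into closed trails that decompose $\Gamma'$.

A \emph{stretch} is the sequence of real edges, possibly empty, between two consecutive dummy half-edges of such a closed trail. The stretches do not depend on the bijections. They satisfy (S1), and those that do not end at a port satisfy (S2). Call a stretch that ends at a port \emph{bad} if its two ends meet half-edges with the same label.

A \emph{switch} exchanges the dummy half-edges assigned to two ports $p,p'$ at the same vertex. It is \emph{permitted} if $p$ and $p'$ belong to different stretches and neither stretch is bad afterwards. For fixed $p$, at most $4\kappa+1$ other ports $p'$ give a switch that is not permitted. Indeed, at most $2\kappa$ would make the stretch of $p$ bad, at most $2\kappa$ would make their own stretch bad, and at most one lies on the stretch of $p$.

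Permitted switches therefore eliminate all bad stretches. Among the choices with no bad stretch, take one with the fewest closed trails. Suppose that the ports at some rich vertex lie in different closed trails. Then some port $p$ has at least $5\kappa>4\kappa+1$ of these ports outside its own closed trail. A permitted switch merges two closed trails, a contradiction.

Hence, for each rich vertex, all trails that end there lie in one closed trail. Consecutive trails of the original tour have ends at a common rich vertex. So there is just one closed trail, and it is an $\ell$-safe tour of $\Gamma'$.
\end{proof}

\begin{theorem}\label{thm:good}
Every admissible multigraph has a good Euler tour.
\end{theorem}

\begin{proof}
We use induction on the number of real vertices of the multigraph $\Gamma$. Write $\partial X$ for the number of edges leaving $X$. If no cut with at most $2\kappa$ edges separates two real vertices, apply Lemma~\ref{lem:core}.

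Otherwise, choose a minimal set $X$ with $\partial X\le2\kappa$ that contains one real vertex and misses another. By minimality, $\Gamma[X]$ is connected. If $X$ is partitioned into sets $Y,Y'$ that both contain real vertices, then $\partial Y,\partial Y'>2\kappa$. So the number of edges between $Y$ and $Y'$ is $(\partial Y+\partial Y'-\partial X)/2>\kappa$.

Let $\Gamma_1$ be obtained by contracting $X$ to a dummy vertex, and $\Gamma_2$ by contracting its complement to a dummy vertex $z$. In both cases we delete loops. Both multigraphs are admissible. By induction, $\Gamma_1$ has a good tour. Its excursions from the contracted vertex pair up the edges of the cut. By Menger's theorem and Lemma~\ref{lem:core}, $\Gamma_2$ has a good tour with these pairs as its transitions at $z$. Replace each passage through $z$ by the corresponding excursion. This gives an Euler tour of $\Gamma$.

Consider a nonempty closed segment of length at most $\ell$. If it avoids the cut, then it is a segment of one of the two good tours. Otherwise it crosses the cut at least twice. The part from one crossing to the next, including both, is then a closed segment of one of the two tours, based at the contracted vertex. In either case, the segment has an inner dummy vertex of $\Gamma$.
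\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $d$ is even, at the cost of halving $\eps$. With $\delta/2$ as the constant in the statement, $G$ is an admissible multigraph without dummy vertices. A good tour of $G$ is $(\lambda-\eps)d$-self-avoiding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GH}]
In both cases, the number of edges of each component is divisible by $\ell$. By Theorem~\ref{thm:main} with $\eps=1/2$, each component has an $\ell$-self-avoiding Euler tour. Cut it into segments of length $\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
Delete a perfect matching, and apply Theorem~\ref{thm:main} with $\eps/2$ to each remaining component. Cutting the tours leaves fewer than $d$ edges in each of at most $n/d$ components.
\end{proof}

\section{Conclusion and future work}

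We proved Conjecture~\ref{conj} for all long paths in $2\ell$-regular graphs, and for all long paths of even length in $\ell$-regular bipartite graphs. We did not compute $\ell_0$, and the value given by the proof is very large. More generally, a graph as in Theorem~\ref{thm:main} decomposes into paths of any prescribed lengths that are at most $(1-\eps)d$ and sum to its number of edges.

Our method does not control where the paths end. For this reason it does not prove the conjecture of Favaron, Genest, and Kouider, in which every vertex must be an end of exactly one path. The same obstacle appears in the bipartite case of Conjecture~\ref{conj} for odd paths, and in the conjecture of Kouider and Lonc~\cite{KL} that the paths in Theorem~\ref{thm:GH} can be chosen with exactly two ends at each vertex. Lemma~\ref{lem:pack} already distributes the ends evenly over neighborhoods, and making this exact at each vertex is the natural next step. It would also be interesting to know whether Theorem~\ref{thm:main} holds for all Eulerian graphs of minimum degree $d$.

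\end{document}
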